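# The Gaussian Constant on the Cube and Beyond: The Sharp $L^1$ Poincaré Inequality and Vector-Valued Extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real function on the uniform cube $\{-1,1\}^n$, and let $|\nabla f|$ be the Euclidean length of its discrete gradient. The $L^1$ Poincaré inequality bounds $\mathbb E|f-\mathbb Ef|$ by a dimension-free multiple of $\mathbb E|\nabla f|$. Gaussian half-spaces show that the multiple is at least $\sqrt{\pi/2}$. The earlier upper bounds known to us are only slightly below $\pi/2$.

We prove that the Gaussian value is the best constant:
$$\mathbb E|f-\mathbb Ef|\le\sqrt{\pi/2}\;\mathbb E|\nabla f|.$$
The noise flow reduces the problem to a functional of a random bridge with jumps. We add Brownian noise to the bridge and follow the gap between this functional and an explicit benchmark. An inequality for occupation densities gives a differential inequality that rules out a positive gap.

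The same comparison gives Pisier's inequality on the cube, with Gaussian coefficients and constant $\pi/2$, for functions with values in $L^q$, $1\le q\le2$. It also bounds the expected rescaled range of every exchangeable sample. On strongly biased cubes, the Gaussian constant fails.

## I. Introduction

Let $X$ be uniform on $\{-1,1\}^n$. For a real function $f$ on the cube, put
$$D_if(x)=\frac{f(x)-f(x^{\oplus i})}{2},\qquad \nabla f=(D_1f,\dots,D_nf),$$
where $x^{\oplus i}$ is $x$ with its $i$th sign reversed. Let $C_1$ be the least constant such that
$$\mathbb E|f-\mathbb Ef|\le C_1\,\mathbb E|\nabla f| \tag{1}$$
for all $n$ and $f$. In Gaussian space the best constant is $\sqrt{\pi/2}$, and the central limit theorem gives $C_1\ge\sqrt{\pi/2}$. Ben Efraim and Lust-Piquard proved $C_1\le\pi/2$ [1]. Ivanisvili, Li, van Handel, and Volberg proved $C_1<\pi/2$ and left open whether $C_1$ exceeds the Gaussian value [2].

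Two obstacles separate the cube from Gaussian space. First, the Euclidean length of the discrete gradient has no coarea formula, so (1) does not reduce to an inequality for sets. Second, the semigroup proof produces sums $\sum_i a_i\xi_i$ of standardized biased bits. Cauchy–Schwarz bounds their first absolute moment by $|a|$, whereas Gaussian variables give $\sqrt{2/\pi}\,|a|$. The Gaussian bound can fail at a fixed noise level, as a single nearly unbiased bit shows.

We show that this bound becomes true after integration over all noise levels, and conclude that $C_1=\sqrt{\pi/2}$.

### A. Related Work

A dimension-free form of (1) goes back to Talagrand [3]; see also Bobkov and Götze [4]. The Gaussian interpolation argument is due to Maurey and Pisier [5]. Ivanisvili and Stone obtained an explicit improvement on $\pi/2$, of order $10^{-4}$ [6]. We are not aware of a later improvement. For Boolean-valued functions, Durcik, Ivanisvili, Roos, and Xie proved (1) with the sharp constant $1$ [7], so the Boolean and real-valued problems have different answers.

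The closest earlier work is [2]. The dual formulation of (1) and the representation of the gradient by biased sums come from that paper and from Ivanisvili, van Handel, and Volberg [8]. Lemma 2 below restates them.

The form of our gap argument in Section IV follows the proof of the Courtade–Kumar conjecture by Mahdavifar and Beirami [9], which builds on the flow method of Chen, Gohari, and Nair [10]. They treat the excess over a benchmark as a function of the noise and express its derivative through a boundary quantity. A local comparison, exact for the benchmark, then excludes a positive maximum. Here the analogous quantity is an occupation density, and Lemma 4 plays a role similar to that of their edge estimate. We use none of their inequalities.

Several other ingredients are classical. Our bridges have exchangeable increments in the sense of Kallenberg [11]. The factorization in the Appendix is a marked version of the first-passage formula for Lévy processes [12, Ch. II]. The product in our benchmark occurs in the birthday problem with unequal probabilities [13].

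### B. Contributions and Organization

The first contribution is Theorem 8, which determines $C_1$ and gives a smaller explicit constant in each dimension. Section II reduces the theorem to an integrated Khintchine inequality. Section III proves the key estimate: the mean occupation density of a bridge is largest at its starting level. Section IV turns this estimate into a differential inequality for the gap. The resulting Proposition 7 solves the Khintchine problem exactly in every dimension. Section V completes the proof.

The second contribution, in Section VI, consists of the vector-valued extension, the bound for the rescaled range, and examples that limit further extensions. The Appendix proves the first-passage factorization.

## II. Preliminaries

### A. Notation

For vectors, $|\cdot|$ is the Euclidean norm. Define
$$w(x)=(1+|x|)e^{-|x|},\qquad N(a)=\int_0^\infty\Big(1-\prod_{i=1}^n w(\tau a_i)\Big)\frac{d\tau}{\tau^2}.$$
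Let
$$Q(n)=\sum_{k=1}^n\frac{n!}{(n-k)!\,n^k}$$
be Ramanujan's $Q$-function. Integration by parts gives, for $v\ge0$,
$$\int_0^\infty\big(1-e^{-\tau^2v/2}\big)\frac{d\tau}{\tau^2}=\sqrt{\pi v/2}. \tag{2}$$

**Lemma 1 (The benchmark).** We have $w(x)\ge e^{-x^2/2}$ and $Q(n)<\sqrt{\pi n/2}$. For $a\in\mathbb R^n$,
$$N(a)\le \frac{Q(n)}{\sqrt n}\,|a|,$$
with equality when all $|a_i|$ are equal.

*Proof.* The function $y\mapsto\log w(\sqrt y)$ vanishes at $0$ and has derivative $-1/(2+2\sqrt y)$. It is therefore convex, and it exceeds $-y/2$ for $y>0$. By Jensen's inequality, for $a\ne0$ and $\tau>0$,
$$\prod_i w(\tau a_i)\ge w(\tau|a|/\sqrt n)^n>e^{-\tau^2|a|^2/2}.$$
Also $N$ is homogeneous of degree one, and integration by parts gives
$$N(1,\dots,1)=n\int_0^\infty(1+\tau)^{n-1}e^{-n\tau}\,d\tau=Q(n).$$
Together with (2), this proves the claims. ∎

### B. Fourier Analysis and Noise Flow

The characters $\chi_A(x)=\prod_{i\in A}x_i$ satisfy $D_i\chi_A=\mathbf 1_{\{i\in A\}}\chi_A$. Put $\mathcal L=\sum_iD_i$ and $T_\rho\chi_A=\rho^{|A|}\chi_A$. Define
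$$\mathcal L^{-1}g=\sum_{A\ne\varnothing}\frac{\widehat g(A)}{|A|}\chi_A=\int_0^1(T_\rho g-\mathbb Eg)\frac{d\rho}{\rho}.$$
Parseval's identity gives
$$\mathbb E[(f-\mathbb Ef)g]=\mathbb E\langle\nabla f,\nabla\mathcal L^{-1}g\rangle. \tag{3}$$

Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$, and independent of $X$. Let $x^p$ be obtained from $x$ by reversing the coordinates with $U_i\le p$. Then $T_{1-2p}g(x)=\mathbb Eg(x^p)$.

### C. Bridge Reduction

For $a\in\mathbb R^n$, set
$$S_a(p)=\sum_i a_i\big(\mathbf 1_{\{U_i\le p\}}-p\big),\qquad F(a)=\int_0^1\mathbb E|S_a(p)|\,\frac{dp}{p}.$$
Since $S_a(1-p)$ has the law of $-S_a(p)$,
$$F(a)=\int_0^{1/2}\frac{\mathbb E|S_a(p)|}{p(1-p)}\,dp. \tag{4}$$

**Lemma 2 (Bridge reduction).** For every real function $g$, every vertex $x$, and every $a\in\mathbb R^n$,
$$\langle a,\nabla\mathcal L^{-1}g(x)\rangle=-\int_0^{1/2}\frac{\mathbb E[g(x^p)S_a(p)]}{p(1-p)}\,dp. \tag{5}$$
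In particular, $|\langle a,\nabla\mathcal L^{-1}g(x)\rangle|\le\|g\|_\infty F(a)$.

*Proof.* Put $\rho=1-2p$. Let $g_0$ and $g_1$ be the means of $g(x^p)$ given $U_i>p$ and $U_i\le p$, respectively. Then
$$D_iT_\rho g(x)=\frac\rho2(g_0-g_1)=-\frac{\rho\,\mathbb E[g(x^p)(\mathbf 1_{\{U_i\le p\}}-p)]}{2p(1-p)}.$$
Multiply by $a_i$, sum over $i$, and integrate against $d\rho/\rho$. This gives (5), and (4) gives the bound. ∎

## III. Bridge Geometry and the Occupation Inequality

To estimate $F$, we let the bridge end at an arbitrary level and add Brownian noise. Let $B$ be a standard Brownian bridge on $[0,1]$, independent of the $U_i$. For $m\ge0$, $b\in\mathbb R^m$, $s\in\mathbb R$, and $v\ge0$, put
$$Y_p=ps+\sqrt v\,B_p+S_b(p),\qquad H_b(s,v)=\int_0^1\mathbb E|Y_p|\,\frac{dp}{p}.$$
Thus $Y$ runs from $0$ to $s$, and $F(a)=H_a(0,0)$. We will use the reversal identity
$$Y_{1-p}\overset{d}{=}s-Y_p. \tag{6}$$
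Since $\mathbb E|Y_p|\le p|s|+\sqrt{p(v+|b|^2)}$, the function $H_b$ is continuous and
$$0\le H_b(s,v)\le|s|+2\sqrt{v+|b|^2}. \tag{7}$$

For $v>0$ and $0<p<1$, the variable $Y_p$ is a finite mixture of Gaussians. Its density $\psi_p$ is smooth and bounded by $(2\pi vp(1-p))^{-1/2}$, which is integrable in $p$. Define the mean occupation density
$$\Lambda(x)=\int_0^1\psi_p(x)\,dp.$$
We suppress its dependence on $b,s,v$.

**Lemma 3 (Flow identities).** For $v>0$ and $c\in\mathbb R$,
$$H_{(b,c)}(0,v)=H_b(-c,v), \tag{8}$$
$$\partial_sH_b=\int_0^s\Lambda(x)\,dx, \tag{9}$$
$$\partial_vH_b+\tfrac12\partial_s^2H_b=\Lambda(0). \tag{10}$$

*Proof.* Put $R_p=\sqrt vB_p+S_b(p)$. Conditioning on whether the jump $c$ has occurred gives
$$H_{(b,c)}(0,v)=\int_0^1\mathbb E|R_p+c(1-p)|\,dp+\int_0^1\frac{1-p}{p}\,\mathbb E|R_p-cp|\,dp.$$
By reversal, the first integral equals $\int_0^1\mathbb E|R_p-cp|\,dp$. Adding the two proves (8).

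The Gaussian part of $Y_p$ has variance $vp(1-p)$. Hence
$$\partial_s\mathbb E|Y_p|=p\,\mathbb E\operatorname{sgn}Y_p,\qquad \partial_s^2\mathbb E|Y_p|=2p^2\psi_p(0),$$
$$\partial_v\mathbb E|Y_p|=p(1-p)\psi_p(0).$$
The bound on $\psi_p$ justifies differentiating $H_b$ under the integral. Identity (10) follows from $p(1-p)+p^2=p$. Finally, (6) gives
$$\partial_sH_b=\frac12\int_0^1\mathbb E\big[\operatorname{sgn}Y_p+\operatorname{sgn}(s-Y_p)\big]\,dp.$$
Almost surely, the bracket is $2\operatorname{sgn}s$ if $Y_p$ lies between $0$ and $s$, and zero otherwise. This proves (9). ∎

The next lemma compares the right sides of (9) and (10). Its proof takes the part of a path between the first visit to $x$ and a later visit, and moves this loop to the beginning of the path.

**Lemma 4 (The occupation inequality).** For $v>0$ and every $x\in\mathbb R$,
$$\Lambda(x)\le\Lambda(0).$$
Equality holds if $x$ lies strictly between $0$ and $s$ and $sb_j\le0$ for all $j$.

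*Proof.* Let $\varphi_t$ be the centered Gaussian density of variance $vt$. For $J\subseteq[m]$, put $b_J=\sum_{j\in J}b_j$, and define the kernel
$$u_y(t,J)=e^{-mt}\,t^{|J|}\varphi_t(y-b_J),\qquad t>0.$$
Convolve nonnegative kernels in both variables:
$$(k*k')(t,J)=\sum_{I\subseteq J}\int_{[0,t)}k(r,I)\,k'(t-r,J\setminus I)\,dr.$$
We also allow a nonnegative measure $h(dr,I)$ in place of $k(r,I)\,dr$. By Tonelli's theorem, the operation is associative and commutative.

Put $d=s-b_{[m]}$. Conditioning on $J=\{j:U_j\le p\}$ and using the density of a Brownian bridge from $0$ to $d$, we get
$$\psi_p(x)=\sum_{J\subseteq[m]}p^{|J|}(1-p)^{m-|J|}\,\frac{\varphi_p(x-b_J)\,\varphi_{1-p}(s-x-b_{[m]\setminus J})}{\varphi_1(d)}.$$
Therefore
$$e^{-m}\varphi_1(d)\,\Lambda(x)=(u_x*u_{s-x})(1,[m]). \tag{11}$$

Fix $x$. Lemma 11 in the Appendix provides a nonnegative measure $h$ such that
$$u_x=h*u_0,\qquad h*u_{s-x}\le u_s.$$
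The second relation is an equality under the stated conditions on $x$ and $b$. Consequently,
$$u_x*u_{s-x}=u_0*(h*u_{s-x})\le u_0*u_s.$$
Apply (11) at $x$ and at $0$. ∎

## IV. Growth of the Gap Under Brownian Noise

### A. The Differential Inequality

Extend the benchmark by
$$K_b(s,v)=\int_0^\infty\Big(1-w(\tau s)\,e^{-\tau^2v/2}\prod_jw(\tau b_j)\Big)\frac{d\tau}{\tau^2}.$$
Then $K_a(0,0)=N(a)$. By Lemma 1 and (2), $K_b$ is continuous and
$$0\le K_b(s,v)\le\sqrt{\tfrac\pi2\,(s^2+v+|b|^2)}. \tag{12}$$

Define the gap $\Delta_b=H_b-K_b$. The benchmark also satisfies (8), so
$$\Delta_{(b,c)}(0,v)=\Delta_b(-c,v). \tag{13}$$
When there are no jumps,
$$H_\varnothing(0,v)=\sqrt{\frac{2v}\pi}\int_0^1\sqrt{\frac{1-p}{p}}\,dp=\sqrt{\frac{\pi v}2}=K_\varnothing(0,v). \tag{14}$$
For $s\ne0$, let
$$\mathcal A=\partial_v+\frac12\partial_s^2-\frac1s\partial_s.$$

**Proposition 5 (Gap growth).** For $s\ne0$ and $v>0$, we have $\mathcal A\Delta_b\ge0$. Equality holds if $sb_j\le0$ for all $j$.

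*Proof.* We have $w'(x)=-xe^{-|x|}$ and $w''(x)=(|x|-1)e^{-|x|}$. Thus $\frac12w''(x)-w'(x)/x=\frac12w(x)$, and
$$\mathcal A\big[w(\tau s)e^{-\tau^2v/2}\big]=0.$$
The relevant derivatives of the integrand of $K_b$ are bounded by $(1+|s|)e^{-\tau^2v/2}$. We may therefore differentiate under the integral to get $\mathcal AK_b=0$. By (9) and (10),
$$\mathcal A\Delta_b=\mathcal AH_b=\frac1s\int_0^s[\Lambda(0)-\Lambda(x)]\,dx.$$
Both claims now follow from Lemma 4. ∎

### B. Excluding a Positive Gap

**Lemma 6 (Maximum principle).** Let $\Omega$ be either $\{s\ge0,\ v>0\}$ or $\{s\le0,\ v>0\}$. Let $\Delta$ be continuous on $\Omega$, and for $s\ne0$ let it be twice differentiable in $s$ and once in $v$. Suppose that $\mathcal A\Delta\ge0$ for $s\ne0$, and that
$$\Delta(0,v)\le0,\qquad \Delta(s,v)\le C(1+|s|+\sqrt v).$$
Then $\Delta\le0$ on $\Omega$.

*Proof.* Suppose $\Delta(s_0,v_0)>0$. For small $\varepsilon>0$, the function
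$$\Delta^\varepsilon=\Delta-\varepsilon(s^2+v/2)$$
is positive at $(s_0,v_0)$ and tends to $-\infty$ at infinity. It attains a positive maximum on $\Omega\cap\{v\ge v_0\}$, necessarily at a point with $s\ne0$. At that point,
$$\partial_s\Delta^\varepsilon=0,\qquad \partial_s^2\Delta^\varepsilon\le0,\qquad \partial_v\Delta^\varepsilon\le0.$$
The last inequality also holds if the maximum is at $v=v_0$. Thus $\mathcal A\Delta^\varepsilon\le0$ there. But $\mathcal A(s^2+v/2)=-1/2$, so $\mathcal A\Delta^\varepsilon\ge\varepsilon/2$, a contradiction. ∎

**Proposition 7 (Bridge comparison).** We have $H_b(s,v)\le K_b(s,v)$ for all $b$, $s$, and $v\ge0$. In particular,
$$F(a)\le N(a),$$
with equality if all $a_i\ge0$. Hence
$$\max_{a\in\mathbb R^n,\ |a|=1}F(a)=\frac{Q(n)}{\sqrt n}.$$

*Proof.* We induct on the length of $b$. The boundary condition $\Delta_b(0,v)\le0$ is (14) for length zero. For positive length, it follows from (13) and the induction hypothesis. Bounds (7) and (12) give the growth condition. By Proposition 5, Lemma 6 applies on both sides of $s=0$, so $\Delta_b\le0$ for $v>0$. Continuity covers $v=0$.

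If all entries of $b$ are nonnegative, then $\mathcal A\Delta_b=0$ for $s<0$. The same induction applies to $-\Delta_b$ on $\{s\le0\}$, because the point $-c$ in (13) lies in that region. Thus $\Delta_b=0$ there.

Take $s=v=0$ for the claims about $F$ and $N$, and use Lemma 1 for the maximum. ∎

## V. Proof of the Main Theorem

**Theorem 8 (Main Theorem).** For every $n\ge1$ and all real functions $f,g$ on $\{-1,1\}^n$,
$$\mathbb E|f-\mathbb Ef|\le\mathbb EN(\nabla f)\le\frac{Q(n)}{\sqrt n}\,\mathbb E|\nabla f|\le\sqrt{\frac\pi2}\;\mathbb E|\nabla f|, \tag{15}$$
and
$$\max_x|\nabla\mathcal L^{-1}g(x)|\le\frac{Q(n)}{\sqrt n}\,\|g\|_\infty\le\sqrt{\frac\pi2}\;\|g\|_\infty. \tag{16}$$
In both statements, $\sqrt{\pi/2}$ is the best constant independent of $n$. In particular, $C_1=\sqrt{\pi/2}$.

*Proof.* Lemma 2 and Proposition 7 give
$$|\langle a,\nabla\mathcal L^{-1}g(x)\rangle|\le\|g\|_\infty N(a). \tag{17}$$
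Maximizing over unit vectors $a$ and using Lemma 1 proves (16). For (15), take $g=\operatorname{sgn}(f-\mathbb Ef)$ in (3), apply (17) at each $x$ with $a=\nabla f(x)$, and use Lemma 1.

For sharpness, fix $k>0$, put $\eta(t)=\tanh(kt)$, and let $f_n(x)=\eta(n^{-1/2}\sum_ix_i)$. Taylor's formula gives, uniformly in $x$,
$$|\nabla f_n(x)|=\eta'\Big(n^{-1/2}\sum_ix_i\Big)+O_k(n^{-1/2}).$$
Also $\mathbb Ef_n=0$. With $G$ standard Gaussian, the central limit theorem yields
$$C_1\ge\frac{\mathbb E|\eta(G)|}{\mathbb E\eta'(G)}.$$
As $k\to\infty$, the numerator tends to $1$ and the denominator tends to $\sqrt{2/\pi}$. Finally, by (3), a smaller dimension-free constant in (16) would give a smaller one in (1). ∎

The first inequality in (15) is an equality for $f(x)=x_1$. It is therefore sharp both for dictators and in the Gaussian limit.

## VI. Vector-Valued Functions: Extensions and Counterexamples

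Let $G,G_1,\dots,G_n$ be independent standard Gaussians, independent of all other variables.

### A. Pisier's Inequality with Gaussian Coefficients

**Proposition 9.** Let $1\le q\le2$, and let $f$ map the cube into a real space $L^q(\mu)$. Then
$$\mathbb E\|f-\mathbb Ef\|^q\le\Big(\frac\pi2\Big)^q\,\mathbb E\Big\|\sum_iG_iD_if(X)\Big\|^q. \tag{18}$$
For $q=1$, the constant is best possible.

*Proof.* By Fubini's theorem, it suffices to treat real $f$. Let $\Theta$ be an independent uniform angle in $(0,\pi/2)$, and put
$$P=\sin^2(\Theta/2),\qquad Z_a=\frac{S_a(P)}{\sqrt{P(1-P)}}.$$
The substitution $p=\sin^2(\theta/2)$ has $dp=\sqrt{p(1-p)}\,d\theta$. Thus (3) and (5) give
$$\mathbb E[(f-\mathbb Ef)g]=-\frac\pi2\,\mathbb E\big[g(X^P)Z_{\nabla f(X)}\big].$$
The vector $X^P$ is uniform. By Hölder's inequality and duality, it remains to prove, for each fixed $a$,
$$\mathbb E|Z_a|^q\le|a|^q\,\mathbb E|G|^q. \tag{19}$$

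Reversal and the same substitution give $H_a(0,v)=\frac\pi2\mathbb E|Z_a+\sqrt vG|$. By Proposition 7 and (12),
$$\mathbb E|Z_a+\sqrt v\,G|\le\sqrt{\tfrac2\pi(|a|^2+v)}=\mathbb E\big||a|G_1+\sqrt v\,G\big|. \tag{20}$$
Taking $v=0$ proves (19) for $q=1$. For $q=2$, (19) is an equality. For $1<q<2$, scaling shows that
$$\int_0^\infty\big(\mathbb E|z+\sqrt vG|-\mathbb E|\sqrt vG|\big)\,v^{(q-3)/2}\,dv=c_q|z|^q.$$
Here $0<c_q<\infty$, because at $z=1$ the bracket is positive and is $O(\min\{1,v^{-1/2}\})$. Subtract $\mathbb E|\sqrt vG|$ from both sides of (20) and integrate against $v^{(q-3)/2}\,dv$ to obtain (19).

For $q=1$ and real $f$, (18) is (1) with constant $\sqrt{\pi/2}$, which is sharp. ∎

### B. The Rescaled Range

Let $y_1,\dots,y_n$ be exchangeable real random variables that are almost surely not all equal, and let $\bar y$ be their average. Put $a_i=y_i-\bar y$, $\Sigma_k=a_1+\dots+a_k$, and
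$$R=\max_{0\le k\le n}\Sigma_k-\min_{0\le k\le n}\Sigma_k,\qquad \sigma=|a|/\sqrt n.$$
The ratio $R/\sigma$ is Hurst's rescaled range. Feller's Brownian approximation [14] gives the value $\sqrt{\pi n/2}$ for its mean. This value is always an upper bound.

**Proposition 10.** $\mathbb E[R/\sigma]\le Q(n)<\sqrt{\pi n/2}$.

*Proof.* Condition on the multiset of values, so that their order is uniformly random. Kac's identity [15] states that for real numbers in uniformly random order,
$$\mathbb E\max_{0\le k\le n}\Sigma_k=\sum_{k=1}^n\frac{\mathbb E\max\{\Sigma_k,0\}}{k}.$$
Hence $\mathbb ER=\sum_k\mathbb E|\Sigma_k|/k$. Since $\sum_ia_i=0$, conditioning on the number of indices with $U_i\le p$ gives
$$F(a)=\sum_{k=1}^n\mathbb E|\Sigma_k|\int_0^1\binom nkp^{k-1}(1-p)^{n-k}\,dp=\mathbb ER.$$
Now apply Proposition 7. ∎

### C. Two Counterexamples

*Biased cubes.* On the uniform cube, $|\nabla f|^2=\sum_i\operatorname{Var}_if$, where $\operatorname{Var}_i$ is the variance in coordinate $i$. With this definition of the gradient, the Gaussian constant fails for biased product measures.

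Take independent bits in $\{0,1\}$ with mean $r=1/n$. Let $f$ be the indicator of the zero vector, and put $t=(1-r)^n$. Then $\mathbb E|f-\mathbb Ef|=2t(1-t)$, while
$$\mathbb E\Big(\sum_i\operatorname{Var}_if\Big)^{1/2}=\sqrt{r(1-r)}\,\big[t\sqrt n+(1-r)^{n-1}\big]\longrightarrow e^{-1}.$$
The ratio tends to $2(1-e^{-1})>1.26>\sqrt{\pi/2}$.

*General norms.* For $q=1$, inequality (18) cannot hold in every normed space, with any fixed constant. The example is essentially Talagrand's [3]. Let $d_H$ be Hamming distance, and equip
$$f(x)=\big(\log(\sqrt n+d_H(x,y))\big)_{y\in\{-1,1\}^n}$$
with the maximum norm. The coordinate $y=x$ gives $\|f(x)-\mathbb Ef\|\ge\frac12\log n-O(1)$.

For fixed $x$ and $y$, the number $D_if(x)_y$ depends only on whether $x_i=y_i$. Its modulus is at most $1/(\sqrt n+d_H(x,y))$. Therefore
$$\Big\|\sum_iG_iD_if(x)\Big\|\le\frac{|\sum_iG_i|}{\sqrt n}+2\max_i|G_i|,$$
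and the right side has mean $O(\sqrt{\log n})$.

## VII. Conclusion

The best dimension-free $L^1$ Poincaré constant on the uniform cube is the Gaussian constant $\sqrt{\pi/2}$. The proof compares biased sums with their benchmark over the whole noise flow. The occupation inequality gives the sign of the resulting differential expression, and a maximum principle removes the jumps one at a time.

We have not determined the best constant in (1) for a fixed dimension: $Q(n)/\sqrt n$ is exact for the bridge problem but only an upper bound for the cube. Nor do we claim that (18) is sharp for $q>1$. The best constant over all biased product measures also remains undetermined here.

## Generative AI Disclosure

An AI system produced the proofs and the text. No step relies on computer calculation, and the proofs have not been formally verified.

## Appendix: First-Passage Factorization

We keep the notation from the proof of Lemma 4.

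**Lemma 11.** For each $x\in\mathbb R$, there is a nonnegative measure $h(dr,I)$ such that
$$h*u_{y-x}\le u_y\qquad\text{for all }y\in\mathbb R.$$
Equality holds if $y=x$. It also holds if $x$ lies strictly between $0$ and $y$ and $yb_j\le0$ for all $j$.

*Proof.* Let $W$ be a standard Brownian motion. Let $\Pi=(\Pi_1,\dots,\Pi_m)$ consist of independent unit-rate Poisson processes, independent of $W$. Put
$$V_r=\sqrt v\,W_r+\sum_jb_j\Pi_j(r),\qquad T=\inf\{r\ge0:V_r=x\}.$$
Right continuity gives $V_T=x$ whenever $T<\infty$. Define
$$h(dr,I)=\mathbb P\big(T\in dr,\ \Pi(T)=\mathbf 1_I\big).$$

Fix $t>0$, $J\subseteq[m]$, and $y\in\mathbb R$. The event $E=\{\Pi(t)=\mathbf 1_J\}$ has probability $e^{-mt}t^{|J|}$. Let $\mathbb P^*$ be the law under which $\Pi$ is conditioned on $E$ and, independently, $\sqrt vW$ is conditioned to end at $y-b_J$ at time $t$. Under this law, $V_t=y$.

For each fixed path of $\Pi$, the time $T$ is a stopping time for $W$. The law of the conditioned Brownian motion has density process
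$$\frac{\varphi_{t-r}(y-b_J-\sqrt vW_r)}{\varphi_t(y-b_J)},\qquad 0\le r<t.$$
Apply optional stopping on $\{T\le r\}$, let $r\uparrow t$ by monotone convergence, and average over $\Pi$. This gives
$$u_y(t,J)\,\mathbb P^*(T<t)=\mathbb E\big[\mathbf 1_E\,\mathbf 1_{\{T<t\}}\,\varphi_{t-T}(y-b_J-\sqrt vW_T)\big].$$

On the event in this expectation, $\Pi(T)=\mathbf 1_I$ for some $I\subseteq J$, and $\sqrt vW_T=x-b_I$. The Gaussian factor is then $\varphi_{t-T}(y-x-b_{J\setminus I})$. By the strong Markov property of $(W,\Pi)$, the probability of $E$ given such a history up to $T$ is $e^{-m(t-T)}(t-T)^{|J\setminus I|}$. Hence
$$u_y(t,J)\,\mathbb P^*(T<t)=(h*u_{y-x})(t,J).$$
This proves the inequality. For the equality cases, we show that $\mathbb P^*(T<t)=1$.

Suppose $y=x$. Almost surely, $\Pi$ has no jump in some interval $(t-\varepsilon,t]$, and on that interval $V_r-x=\sqrt v(W_r-W_t)$. By time reversal, a Brownian bridge almost surely visits its terminal value at times before $t$ and arbitrarily close to $t$. Thus $T<t$.

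Suppose instead that $0<x<y$ and all $b_j\le0$. The path goes from $0$ to $y$ without upward jumps, so it takes the value $x$ before time $t$. The case $y<x<0$ with all $b_j\ge0$ is symmetric. ∎
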